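\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\title[The 2D Muskat problem beyond the maximum principle]{Global well-posedness for the 2D Muskat problem up to and beyond the sharp range of the maximum principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine exactly which slope bounds $-m\le f_x\le M$ are preserved by the 2D Muskat equation in the stable regime, and we construct global classical solutions with curvature $O(1/t)$ for all bounded data in this range. The range includes slopes up to $2.98$ and products $Mm$ up to $7.8$; the previous threshold for both was $1$. We then prove global regularity in two settings where the maximum principle fails: in a neighborhood of this range, and under the one-sided condition $f_0'\ge -m_*$, where $m_*>0$ is an absolute constant and $M$ is arbitrary. The solutions are unique when the initial slope is uniformly continuous.
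\end{abstract}

\maketitle

\section{Introduction}

The Muskat problem \cite{Muskat} concerns two incompressible fluids which move through a porous medium according to Darcy's law. Suppose that the viscosities agree and that the heavier fluid lies below the graph of $f(t,\cdot)$. In suitable units the interface then solves
\begin{equation}\label{e:f}
f_t(t,x)=\int_\R\frac{\delta_hf(t,x)-hf_x(t,x)}{\delta_hf(t,x)^2+h^2}\,dh,\qquad \delta_hf(t,x)=f(t,x+h)-f(t,x);
\end{equation}
see \cite{CG07,CG09}. Integrals are principal values where necessary. The equation is invariant under $f\mapsto-f$, under $x\mapsto -x$, and under the scaling $r^{-1}f(rt,rx)$, so the slope is a critical quantity.

C\'ordoba and Gancedo proved local well-posedness in $H^k$, $k\geq3$, and a maximum principle for slopes less than $1$ \cite{CG07,CG09}. Global weak solutions were constructed for slopes less than $1$ in \cite{CCGS}, and for monotone data in \cite{DLL}. Constantin, Gancedo, Shvydkoy and Vicol \cite{CGSV} showed that no singularity forms while $f_x$ is bounded and uniformly continuous. Using their criterion, Cameron \cite{Cameron} obtained global classical solutions for all $f_0\in W^{1,\infty}(\R)$ with
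\begin{equation}\label{e:beta}
\beta(f_0'):=(\sup f_0')(\sup -f_0')<1.
\end{equation}
His solutions obey the maximum principle for the slope, have curvature $O(1/t)$, and are unique for $C^{1,\epsilon}$ data.

Later work has allowed large slopes in other ways. Global solutions exist when the $\dot H^{3/2}$ norm is small \cite{CL,AN}. Local solutions exist for $C^1$ data \cite{CNX}, and for data satisfying \eqref{e:beta} on short intervals \cite{XCCHN}. To our knowledge, \eqref{e:beta} has remained the weakest condition on the range of the slope known to give global regularity. Some condition is needed, since steep interfaces can turn over \cite{CCFGL}; see also the numerical study in \cite{CGZ}.

Condition \eqref{e:beta} makes the integrand in the equation for $f_x$ have a sign at an extremum of $f_x$. We show that the integral keeps its sign in a much larger range, which can be computed exactly. For $M>0$ put
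\begin{equation}\label{e:Phi}
\Phi(M)=\frac{1+6\tau^2-3\tau^4}{8\tau^3},\qquad \tau=\tan\left(\tfrac13\arctan M\right).
\end{equation}
This function decreases from $\infty$ to $\sqrt3$. Define
\[
\cA=\{(M,m)\in(0,\infty)^2:\ m\le\Phi(M),\ M\le\Phi(m)\}.
\]
By a \emph{classical solution} we mean a pointwise solution of \eqref{e:f} in
\[
C([0,\infty);L^\infty)\cap L^\infty_{loc}([0,\infty);W^{1,\infty})\cap C^1((0,\infty)\times\R)\cap L^\infty_{loc}((0,\infty);W^{2,\infty}).
\]

\begin{theorem}\label{t:main}
Let $(M,m)\in\cA$, and let $f_0\in W^{1,\infty}(\R)$ satisfy $-m\le f_0'\le M$. Then \eqref{e:f} has a global classical solution with data $f_0$ such that
\begin{equation}\label{e:max}
-m\le f_x\le M
\end{equation}
and
\begin{equation}\label{e:curv}
\|f_{xx}(t,\cdot)\|_{L^\infty}\le C/t,\qquad t>0,
\end{equation}
where $C$ depends only on the bounds for $f_0'$. It lies in $C^{1,\alpha}_{loc}((0,\infty)\times\R)$ for all $\alpha<1/2$. If $f_0'$ is uniformly continuous, it is the only classical solution.

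Conversely, if $M,m>0$ and $(M,m)\notin\cA$, there is $f_0\in C_c^\infty(\R)$ with $-m\le f_0'\le M$ whose solution violates \eqref{e:max} for all small $t>0$.
\end{theorem}

The theorem applies whenever $\beta(f_0')\le7.8$. It also applies whenever $\|f_0'\|_{L^\infty}\le L_*$, where $L_*=2.9845\ldots$ is the fixed point of $\Phi$, and $L_*$ is the optimal constant in the maximum principle for $\|f_x\|_{L^\infty}$. For $m=1$ the largest allowed $M$ is $4+3\sqrt3$. As $m\to0$ it is asymptotic to $27/(8m^3)$, where \eqref{e:beta} allows $1/m$.

Thus Theorem \ref{t:main} gives the whole range of slopes in which the conclusions of \cite{Cameron} hold. Global regularity, however, does not end with the maximum principle.

\begin{theorem}\label{t:beyond}
Let $f_0\in W^{1,\infty}(\R)$. The existence, regularity and uniqueness statements of Theorem \ref{t:main}, including \eqref{e:curv}, hold in each of the following cases.
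\begin{enumerate}
\item[(a)] $-m\le f_0'\le M$, where $M>0$ is arbitrary and $0<m\le m_*$ for an absolute constant $m_*>0$. In place of \eqref{e:max} we have $-2m\le f_x\le M$.
\item[(b)] $-m_0-\eta\le f_0'\le M_0+\eta$, where $(M_0,m_0)\in\cA$ and $0<\eta\le\eta_0(M_0,m_0)$. In place of \eqref{e:max} we have $-m_0-3\eta\le f_x\le M_0+3\eta$.
\end{enumerate}
\end{theorem}

Part (a) involves no restriction on $\beta(f_0')$. By Proposition \ref{p:max} it would be false with $m_*>\sqrt3$. We do not compute $m_*$ or $\eta_0$, and we do not identify the full set of pairs $(M,m)$ for which solutions stay regular. The conjecture of \cite{CGSV} that a bound on the slope, of any size, prevents singularities also remains open here, as does uniqueness for general Lipschitz data in our range.

We use the modulus of continuity method of Kiselev, Nazarov and Volberg \cite{KNV}. Its application to $f_x$, with their modulus rescaled by $1/t$, is due to Cameron \cite{Cameron}. His estimates rely on a positive kernel, which we do not have. We replace it with two observations. First, at a maximum of the slope the diffusion term can be rewritten exactly as an integral against $(f_x+m)\,dx$, and the new integrand has a sign precisely when $m\le\Phi(M)$. Second, where a slowly growing modulus is attained, the slope is close to a function with a global maximum and a global minimum at the two points of contact. A quantitative maximum principle is then all that is needed. For Theorem \ref{t:beyond} we use that, in both of its settings, the profiles which increase the slope must have nearly sharp corners. The flow rounds these corners before the slope can grow by much.

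Section 2 recalls the breakthrough argument, and Section 3 proves the sharp maximum principle. Section 4 contains the reduction at two points of contact, Section 5 bounds the diffusion, and Section 6 proves \eqref{e:curv}. Sections 7 and 8 give the a priori estimates for the two parts of Theorem \ref{t:beyond}. Section 9 passes to Lipschitz data, and the appendix proves uniqueness.

\section{Breakthrough Scenario}

Until Section 9 we take $f_0\in C^\infty_c(\R)$. By \cite{CG07} there is a solution on a maximal interval $[0,T_+)$ which is $C^1$ in time with values in every $H^k$. We call its restriction to any $[0,T]\subset[0,T_+)$ a \emph{smooth solution}. It satisfies $\|f(t,\cdot)\|_{L^\infty}\le\|f_0\|_{L^\infty}$ by \cite{CG09}. By \cite[Theorem 1.2]{CGSV}, if $f_x$ is bounded on $[0,T_+)\times\R$ and has a modulus of continuity in $x$ independent of $t$, then $T_+=\infty$. So a bound on the slope together with \eqref{e:curv} gives global existence.

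We will use the following form of the breakthrough argument of \cite{KNV}, proved in \cite[Section 2]{Cameron}.

\begin{lemma}\label{l:break}
Let $\rho$ be increasing, concave and unbounded, with $\rho(0)=0$, $\rho'(0)<\infty$ and $\rho''(0+)=-\infty$. Suppose that a smooth solution violates
\[
|f_x(t,y)-f_x(t,x)|\le\rho(|y-x|/t)
\]
at some positive time. Then there is $t_0>0$ such that the inequality holds for all $t\le t_0$, with equality at time $t_0$ for some $x\ne y$.
\end{lemma}

All our other two-point barriers stay positive as $|y-x|\to0$ and cannot be reached when $|y-x|$ is large. For these, the existence of a first contact at two distinct points follows directly from the decay of $f$ and $f_x$ at infinity.

\section{Equation for $f_x$}

For a bounded function $u$ write $\bar u(x,h)=\frac1h\int_0^hu(x+s)\,ds$. When $u=f_x$, this is the slope of a chord. Differentiating \eqref{e:f}, we find that $u=f_x$ solves
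\begin{equation}\label{e:u}
u_t+Vu_x=\int_\R Q(\bar u(x,h),u(x))\frac{dh}{h^2},\qquad V(x)=\int_\R b(\bar u(x,h))\frac{dh}h,
\end{equation}
where
\begin{equation}\label{e:Q}
b(p)=\frac1{1+p^2},\qquad Q(p,q)=(p-q)A(p,q),\qquad A(p,q)=\frac{2(1+pq)}{(1+p^2)^2}.
\end{equation}
Condition \eqref{e:beta} says that $A>0$ on the range of the slope. To go further, note that $Q=\partial_p\Gamma$ with $\Gamma(p,q)=(p-q)^2/(1+p^2)$. For $a<q$ define
\begin{equation}\label{e:N}
N_{q,a}(p)=\Gamma(p,q)-(p-a)Q(p,q)=\frac{(q-p)\left[(q-p)(1+p^2)+2(p-a)(1+pq)\right]}{(1+p^2)^2}.
\end{equation}

\begin{lemma}\label{l:identity}
Let $a<q$, and let $v\ge a$ be bounded and measurable on $(0,\infty)$, with $v(h)=q+O(h^2)$ as $h\to0$. Put $U(h)=\int_0^h(v-a)$ and $p(h)=\bar v(0,h)=a+U(h)/h$. Then for all $H>0$,
\begin{equation}\label{e:identity}
\int_0^HQ(p,q)\frac{dh}{h^2}=-\int_0^HN_{q,a}(p)\frac{v-a}{U^2}\,dh-\frac{\Gamma(p(H),q)}{U(H)}.
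\end{equation}
\end{lemma}

\begin{proof}
Since $hp'=(v-a)-(p-a)$ and $U=h(p-a)$, we have almost everywhere
\[
\frac d{dh}\frac{\Gamma(p,q)}U=\big((p-a)Q(p,q)-\Gamma(p,q)\big)\frac{v-a}{U^2}-\frac{Q(p,q)}{h^2}.
\]
Integrate, noting that $\Gamma(p,q)/U\to0$ as $h\to0$.
\end{proof}

We write $J[v]=\int_0^\infty Q(p,q)h^{-2}dh$ for the limit of the left side of \eqref{e:identity}.

\begin{lemma}\label{l:Phi}
For $M,m>0$, we have $N_{M,-m}\ge0$ on $[-m,M]$ if and only if $m\le\Phi(M)$. The function $\Phi$ is strictly decreasing, tends to $\sqrt3$ at infinity, and satisfies $M\Phi(M)>7.8$.
\end{lemma}

\begin{proof}
With $p=-r$, the bracket in \eqref{e:N} is $(M+r)(1+r^2)-2(m-r)(Mr-1)$. For $p\in[-m,M]$ it can be negative only if $r>1/M$, and it is then nonnegative exactly when
\[
m\le\psi(r):=r+\frac{(M+r)(1+r^2)}{2(Mr-1)}=\frac{r^3+3Mr^2-r+M}{2(Mr-1)}.
\]
This inequality is automatic for $r>m$. So the condition is $m\le\min_{r>1/M}\psi$. The minimum is strictly decreasing in $M$, because $(M+r)/(Mr-1)$ is.

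The equation $\psi'(r)=0$ reads $2M(r^3-3r)=(1-M^2)(3r^2-1)$. With $M=\tan\theta$ and $r=\cot\alpha$, $0<\alpha<\theta$, it becomes $\sin(3\alpha-2\theta)=0$. Hence $\alpha=2\theta/3$, and the minimum is $(3r^2+6Mr-1)/(2M)$. Substituting $r=(1-\tau^2)/(2\tau)$ and $M=\tau(3-\tau^2)/(1-3\tau^2)$ gives \eqref{e:Phi}. The limit at infinity corresponds to $\tau^2=1/3$. Finally, with $s=\tau^2$,
\[
8s(1-3s)\big(M\Phi(M)-7.8\big)=3-45.4s+172.2s^2+3s^3,
\]
and the first three terms form a quadratic with negative discriminant.
\end{proof}

Call an interval $[q_-,q_+]$ \emph{admissible} if $N_{q_+,q_-}\ge0$ on it and the same holds for the reflected interval $[-q_+,-q_-]$. This is automatic if $q_+q_-\ge-1$. If $q_-<0<q_+$, it means that $(q_+,-q_-)\in\cA$. Since $\Phi$ decreases, subintervals of admissible intervals are admissible.

\begin{proposition}[Maximum principle]\label{p:max}
Let $M,m>0$.
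\begin{enumerate}
\item[(i)] Suppose that $m\le\Phi(M)$. If a smooth solution has $f_0'<M$ and $f_x\ge-m$ on $[0,T]$, then $f_x<M$ on $[0,T]$.
\item[(ii)] Suppose that $m>\Phi(M)$. Then there is $f_0\in C_c^\infty(\R)$ with $-m\le f_0'\le M$, $f_0'(0)=M$ and $f_{xt}(0,0)>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Suppose that $u=f_x$ first reaches $M$ at $(t,x)$. There $u_x=0$ and $u_t\ge0$, while $u_t=J[u(x+\cdot)]+J[u(x-\cdot)]$. Let $v$ be either of these two functions. By Lemmas \ref{l:identity} and \ref{l:Phi},
\[
J[v]\le-\int_0^\infty N_{M,-m}(p)\frac{v+m}{U^2}\,dh,
\]
with a nonnegative integrand. As $v\to0$ at infinity, there is a largest $h_0\geq0$ with $v=M$ on $[0,h_0]$. Just to the right of $h_0$ we have $p<M$, with $p$ and $v$ close to $M$, so the integrand is positive there. Thus $u_t<0$, a contradiction.

(ii) Choose $p_0\in(-m,M)$ with $N_{M,-m}(p_0)<0$, and put $h_1=(M+m)/(p_0+m)$. Let $v=M$ on $[0,1]$, $v=-m$ on $(1,h_1]$, and $v=p_0$ on $(h_1,\infty)$. Then $p=p_0$ on $[h_1,\infty)$, and \eqref{e:identity} gives
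\[
J[v]=-\frac{N_{M,-m}(p_0)}{M+m}>0.
\]
Changing $v$ on $(R,\infty)$, with values in $[-m,M]$, changes $J[v]$ by $O(1/R)$. So we may assume that $v$ has compact support and integral zero. Extend $v$ evenly and mollify it with an even kernel. The averages $p(h)$ change by a uniformly small amount and still equal $M$ for $h\le1/2$, so $J[v]$ stays positive. Then $f_0(x)=\int_0^xv$ has $f_{xt}(0,0)=2J[v]>0$.
\end{proof}

Part (ii), together with the symmetry $f\mapsto-f$, proves the converse in Theorem \ref{t:main}. Part (i), applied to $f$ and $-f$, shows that the bounds $-m<f_x<M$ are preserved when $(M,m)\in\cA$.

\section{Moduli Estimates}

In this section $Q$ and $b$ are any smooth functions with $Q(q,q)=0$, since we will need a second choice in Section 7. Let $u$ be a smooth solution of \eqref{e:u} with $|u|\le L$. Constants depend only on $Q$, $b$ and $L$.

Let $\omega\ge0$ be nondecreasing and concave on $(0,\infty)$; we allow $\omega(0+)>0$. Suppose that at some fixed time
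\begin{equation}\label{e:contact}
|u(w)-u(w')|\le\omega(|w-w'|)\quad\text{for all }w\ne w',\qquad u(y)-u(x)=\omega(\xi),\quad \xi=y-x>0.
\end{equation}
The assumption $y>x$ costs nothing, as \eqref{e:u} is invariant under reflection. At $\xi$ the concave function $\omega$ is touched from below by a smooth function, so it is differentiable there. We set
\[
\kappa=\omega'(\xi)=u_x(x)=u_x(y),\qquad q_+=u(y),\qquad q_-=u(x),\qquad d=q_+-q_-.
\]
Concavity gives $\kappa\xi\le d\le 2L$. We compare $u$ with the function
\[
v(w)=\begin{cases}u(w)-\kappa(w-y),&|w-y|<\xi/2,\\ u(w)-\kappa(w-x),&|w-x|<\xi/2,\\ \max\{q_-,\min\{u(w),q_+\}\},&\text{otherwise}.\end{cases}
\]
For $|h|<\xi/2$ we have $q_+-\omega(|h|)\le u(y+h)\le q_-+\omega(\xi+h)$. By concavity, it follows that
\begin{equation}\label{e:vrange}
q_-+\kappa(\xi-2|h|)\le v(y+h)\le q_++\omega(\xi+h)-\omega(\xi)-\kappa h\le q_+.
\end{equation}
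The symmetric bounds hold near $x$. Therefore
\begin{equation}\label{e:vprop}
q_-\le v\le q_+,\qquad v(y+h)=q_++O(h^2),\qquad v(x+h)=q_-+O(h^2).
\end{equation}

For any measurable $v$ satisfying \eqref{e:vprop}, define
\begin{gather*}
e_+(h)=q_+-\bar v(y,h),\qquad e_-(h)=\bar v(x,h)-q_-,\qquad I_\pm=\int_{|h|<\xi/2}\frac{e_\pm(h)}{|h|}\,dh,\\
D_+=-\int_\R Q(\bar v(y,h),q_+)\frac{dh}{h^2},\qquad D_-=\int_\R Q(\bar v(x,h),q_-)\frac{dh}{h^2}.
\end{gather*}
Then $0\le e_\pm\le d$. Integrating $(q_+-v)+(v-q_-)$ over $[x,y]$ gives
\begin{equation}\label{e:overlap}
e_+(-h)+e_-(h)\ge d\xi/h\qquad\text{for }h\ge\xi.
\end{equation}
For our particular $v$, the definition also gives
\begin{equation}\label{e:ebound}
e_\pm(h)\le\omega(|h|)+\kappa|h|.
\end{equation}

\begin{lemma}\label{l:twopoint}
Under the assumptions \eqref{e:contact},
\[
u_t(y)-u_t(x)\le-D_+-D_-+C\kappa(1+I_++I_-)+C\int_\xi^\infty\frac{\omega(\xi+h)-\omega(\xi)}{h^2}\,dh.
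\]
\end{lemma}

\begin{proof}
Split both integrals in \eqref{e:u} at $|h|=\xi/2$. For $|h|<\xi/2$ we have $\bar u(y,h)=\bar v(y,h)+\kappa h/2$, so
\begin{align*}
Q(\bar u(y,h),q_+)&=Q(\bar v(y,h),q_+)+\tfrac12\kappa h\,\partial_pQ(q_+,q_+)+O\big(\kappa|h|(e_++\kappa|h|)\big),\\
b(\bar u(y,h))&=b(q_+)+O(e_++\kappa|h|).
\end{align*}
The terms containing $\partial_pQ(q_+,q_+)$ and $b(q_+)$ have principal value zero. Thus the range $|h|<\xi/2$ contributes
\begin{equation}\label{e:near}
\int_{|h|<\xi/2}Q(\bar v(y,h),q_+)\frac{dh}{h^2}+O\big(\kappa(I_++\kappa\xi)\big)
\end{equation}
to $u_t(y)$, and the analogous quantity to $u_t(x)$.

Now let $|h|>\xi/2$. At points within distance $|h|$ of $x$ or $y$, \eqref{e:contact} gives
\[
|u-v|\le\kappa\xi/2+\omega(\xi+|h|)-\omega(\xi).
\]
So replacing $\bar u$ by $\bar v$ inside $Q$ costs at most $C\kappa$ plus the last term in the statement. Finally, $|\bar u(y,h)-\bar u(x,h)|\le2L\xi/|h|$, so the remaining parts of the two drift terms differ by at most $C\kappa$.
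\end{proof}

\section{Bounds on Diffusive Terms}

We return to the function $Q$ of \eqref{e:Q}. On the boundary of $\cA$, one of $D_+$ and $D_-$ can vanish for a nonconstant profile. The next lemma shows that they cannot both be small.

\begin{lemma}\label{l:diffusion}
Let $[q_-,q_+]\subset[-L,L]$ be admissible, and let $v$ satisfy \eqref{e:vprop}. Then $D_\pm\ge0$, and $D_++D_-\ge c\,d/\xi$ with $c=c(L)>0$.
\end{lemma}

\begin{proof}
Since $Q(-p,-q)=-Q(p,q)$,
\[
D_+=-J[v(y+\cdot)]-J[v(y-\cdot)],\qquad D_-=-J[-v(x+\cdot)]-J[-v(x-\cdot)].
\]
Each of the four terms is nonnegative by Lemma \ref{l:identity}. If $q_+q_-\ge-1/2$, then $A\ge c$ on $[q_-,q_+]^2$. In this case $D_\pm\ge c\int e_\pm h^{-2}dh$, and \eqref{e:overlap} gives the result.

Suppose that the bound fails in the remaining case. After scaling, $x=0$ and $y=1$, and there are functions $v_n$ and admissible intervals $[-m_n,M_n]$ with $M_nm_n>1/2$ for which $D_++D_-\to0$. Pass to a subsequence such that $M_n\to M>0$, $m_n\to m>0$, and $v_n\to v$ weak-$*$ in $L^\infty$. The averages $p_n(h)=\bar v_n(1,h)$ converge to $p(h)=\bar v(1,h)$ locally uniformly on $(0,\infty)$.

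The part of $J[v_n(1+\cdot)]$ coming from $h>H$ is $O(1/H)$. So \eqref{e:identity} gives in the limit
\[
\Gamma(p(H),M)\le C(p(H)+m)\qquad\text{for all }H>0.
\]
As $\Gamma(-m,M)>0$, this implies $p+m\ge c_1$ for some $c_1>0$. Letting $H\to\infty$ in \eqref{e:identity}, we also have
\[
\int_0^\infty N_{M_n,-m_n}(p_n)\frac{v_n(1+h)+m_n}{h^2(p_n+m_n)^2}\,dh\to0.
\]
The integrands are nonnegative, and we can pass to the limit on compact subsets of $(0,\infty)$. Hence $N_{M,-m}(p(h))\,(v(1+h)+m)=0$ almost everywhere.

Let $Z$ be the finite set of zeros of $N_{M,-m}$ in $[-m,M]$. Almost everywhere on $\{p\in Z\}$ we have $p'=0$. Almost everywhere else, $hp'=v(1+h)-p=-(p+m)\le-c_1$. So $p$ is nonincreasing, and since $1/h$ is not integrable at infinity, its limit $p_\infty$ lies in $Z$. By \eqref{e:N}, a zero $p<M$ must satisfy $(p+m)(1+Mp)<0$. Therefore
\[
p_\infty\in\{M\}\cup(-m,0).
\]
The same argument for $-v_n$ shows that $\bar v(0,h)$ tends to a limit in $\{-m\}\cup(0,M)$. These two sets are disjoint, whereas $\bar v(1,h)-\bar v(0,h)\to0$. This is a contradiction.
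\end{proof}

\section{Modulus Inequality}

We state the curvature bound with a hypothesis that is local and leaves a little room. Both features are needed for Theorem \ref{t:beyond}.

\begin{proposition}\label{p:modulus}
For $L,r>0$ there are $\eps=\eps(L)\in(0,1/2)$ and $\Lambda=\Lambda(L,r)$ with the following property. Let $f$ be a smooth solution on $[0,T]$ with $|f_x|\le L$. Suppose that $[(1-\eps)q_-,(1-\eps)q_+]$ is admissible whenever $q_-<q_+$ are values of $f_x(t,\cdot)$ at two points at most $rt$ apart. Then $|f_{xx}|\le\Lambda/t$ on $(0,T]$.
\end{proposition}

\begin{proof}
We take the modulus of \cite{KNV},
\[
\omega(\xi)=\xi-\xi^{3/2}\quad(\xi\le\delta),\qquad \omega'(\xi)=\frac\gamma{\xi(4+\log(\xi/\delta))}\quad(\xi>\delta).
\]
It is concave and unbounded for $0<\gamma\le\delta\le1/4$. We will choose $\delta$, $\gamma$, $\eps$ and $\Lambda\ge1$ in this order. It suffices to show that $u=f_x$ has modulus $\omega(\Lambda\,\cdot/t)$.

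If not, Lemma \ref{l:break} gives a contact. By scaling we may assume that it occurs at time $t=\Lambda$. Then \eqref{e:contact} holds for some $\xi\le\xi_1:=\omega^{-1}(2L)$, and
\begin{equation}\label{e:lower}
u_t(y)-u_t(x)\ge-\kappa\xi/\Lambda.
\end{equation}
Here $\kappa\le1$, and $e_\pm(h)\le\min\{2|h|,2L\}$ by \eqref{e:ebound}.

\emph{Case 1: $\xi\le\delta$.} Now $d\le\xi\le1/4$, so $A\ge c$ on $[q_-,q_+]^2$. By \eqref{e:vrange}, $e_+(h)\ge c\xi^{-1/2}h^2$ for $-\xi/2<h<0$. So by \eqref{e:near}, the range $|h|<\xi/2$ contributes at most $-c\xi^{1/2}+C\xi$ to $u_t(y)-u_t(x)$.

For $|h|>\xi/2$ write $p_+=\bar u(y,h)$, $p_-=\bar u(x,h)$ and $n(h)=\min\{|h|,1\}$. Then
\[
|p_\pm-q_\pm|\le Cn(h),\qquad |p_+-p_-|\le d,\qquad |p_+-p_-|=\left|\frac1h\int_x^y\delta_hu\right|\le\frac{C\xi n(h)}{|h|}.
\]
In particular $A(p_+,q_+)\ge A(q_+,q_+)-Cn(h)\ge-Cn(h)$, and
\begin{align*}
Q(p_+,q_+)-Q(p_-,q_-)&=(p_+-p_--d)A(p_+,q_+)+(p_--q_-)\big(A(p_+,q_+)-A(p_-,q_-)\big)\\
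&\le C\xi n(h).
\end{align*}
The diffusion and the drift in this range therefore contribute at most $C\xi\int_{\xi/2}^\infty n(h)h^{-2}dh$. Altogether,
\[
u_t(y)-u_t(x)\le-c\xi^{1/2}+C\xi\log(1/\xi)<-\xi
\]
if $\delta$ is small. This contradicts \eqref{e:lower}.

\emph{Case 2: $\delta<\xi\le\xi_1$.} We have $I_\pm\le C(1+\log(\xi/\delta))$ and $\omega(\xi+h)-\omega(\xi)\le\gamma\log(1+h/\xi)$. So Lemma \ref{l:twopoint} gives
\[
u_t(y)-u_t(x)\le-D_+-D_-+C\gamma/\xi.
\]
Let $\lambda=1-\eps$, and require $\Lambda\ge\xi_1/r$. Then $[\lambda q_-,\lambda q_+]$ is admissible. Put
\[
\mu(q)=\frac{A(q,q)}{\lambda A(\lambda q,\lambda q)}\ge\lambda\geq\frac12.
\]
The smooth function $A(p,q)-\mu(q)\lambda A(\lambda p,\lambda q)$ vanishes both for $\lambda=1$ and for $p=q$. Hence
\[
|Q(p,q)-\mu(q)Q(\lambda p,\lambda q)|\le C\eps(p-q)^2.
\]
Also $\int e_\pm^2h^{-2}dh\le C$ and $d\ge\delta/2$. Applying Lemma \ref{l:diffusion} to $\lambda v$, we get $D_++D_-\ge c\delta/\xi-C\eps$. Choose $\gamma$ small compared with $\delta$, and then $\eps$ small compared with $\delta/\xi_1$. This gives $u_t(y)-u_t(x)\le-c\delta/(4\xi_1)$. Since $\kappa\xi\le1$, it contradicts \eqref{e:lower} for large $\Lambda$.
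\end{proof}

If $(M,m)\in\cA$ and $-m<f_0'<M$, then Propositions \ref{p:max} and \ref{p:modulus} give \eqref{e:max} and \eqref{e:curv} for smooth solutions. These are the a priori estimates for Theorem \ref{t:main}.

\section{Bounds for Almost Monotone Data}

We first show that the slope of a long chord changes slowly. Write $z(x)=(x,f(t,x))$.

\begin{lemma}\label{l:chord}
Let $f$ be a smooth solution on $[0,T]$ with $f_0'\le q$, where $q>0$. Suppose that at all times $|z(y)-z(x)|\le K|z(w)-z(x)|$ whenever $y$ lies between $x$ and $w$. Then, with an absolute constant $C$,
\[
f(t,y)-f(t,x)\le q(y-x)+CK(1+q)t\qquad\text{for }x<y.
\]
\end{lemma}

\begin{proof}
Let $g(w)=f(t,w)-qw$. Suppose that $g(y)-g(x)$ has a positive maximum over $\{x\le y\}$ at the pair $(x,y)$. Then $f_x(x)=f_x(y)=q$, and
\begin{equation}\label{e:g}
g\le g(y)\ \text{ on }[x,\infty),\qquad g\ge g(x)\ \text{ on }(-\infty,y].
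\end{equation}
With $F(Z)=(Z_2-qZ_1)/|Z|^2$, equation \eqref{e:f} gives
\begin{equation}\label{e:chord}
f_t(y)-f_t(x)=\int_\R\big[F(z(w)-z(y))-F(z(w)-z(x))\big]\,dw.
\end{equation}
Let $R=|z(y)-z(x)|$. Where $|z(w)-z(x)|\ge2R$, the integrand is at most $C(1+q)R/\max\{R,|w-x|\}^2$. The remaining $w$ lie in an interval of length $4R$. By \eqref{e:g}, $F(z(w)-z(y))$ can be positive only for $w<x$, and $-F(z(w)-z(x))$ only for $w>y$. In these cases they are at most $(1+q)K/R$. So $f_t(y)-f_t(x)<CK(1+q)$. Thus, for any $\eps>0$, $g(y)-g(x)$ cannot have a first contact with $\eps+CK(1+q)t$.
\end{proof}

To get estimates that are uniform in $M$, we parametrize the interface by $s=x+f(t,x)$. Assume that $f_x\ge-1/2$, and put
\[
\sigma(t,s)=\frac{\partial x}{\partial s}=\frac1{1+f_x}\in(0,2].
\]
Horizontal tangents have $\sigma=1$, and steep ones have $\sigma$ near $0$. Distances along the graph are comparable to differences of $s$, so the constant $K$ in Lemma \ref{l:chord} is absolute. Define
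\begin{gather*}
W(p)=p^2+(1-p)^2,\qquad \Pi(p,q)=pq+(1-p)(1-q),\\
G(p,q)=\frac{2(p-q)\Pi(p,q)}{W(p)^2}=\partial_p\frac{(p-q)^2}{W(p)}.
\end{gather*}
In \eqref{e:u} substitute $k=h+\delta_hf(x)$, and abbreviate $\bar u=\bar u(x,h)$, $\bar\sigma=\bar\sigma(s,k)$. Then $h=k\bar\sigma$, $dh=\sigma(s+k)\,dk$, and
\[
1+\bar u^2=\frac{W(\bar\sigma)}{\bar\sigma^2},\qquad \bar u-u=\frac{\sigma-\bar\sigma}{\sigma\bar\sigma},\qquad 1+\bar uu=\frac{\Pi(\bar\sigma,\sigma)}{\sigma\bar\sigma}.
\]
The substitution respects principal values, since it is smooth and $k-h$ is bounded. With $\tilde V=f_t+(1+u)V$, the chain rule gives
\begin{equation}\label{e:sigma}
\sigma_t+\tilde V\sigma_s=\int_\R G(\bar\sigma,\sigma(s))\,\sigma(s+k)\frac{dk}{k^2},\qquad \tilde V=\int_\R\frac{\sigma(s+k)}{W(\bar\sigma)}\frac{dk}k.
\end{equation}
Now insert $\sigma(s+k)=\bar\sigma+k\partial_k\bar\sigma$ and integrate by parts, using that $\bar\sigma\to1$ as $k\to\pm\infty$. We find that $\sigma$ solves an equation of the form \eqref{e:u}, with $Q$ and $b$ replaced by
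\begin{equation}\label{e:Qtilde}
\tilde Q(p,q)=p\,G(p,q)+\frac{(p-q)^2}{W(p)},\qquad \tilde b(p)=\frac p{W(p)}.
\end{equation}

The diffusion in \eqref{e:sigma} degenerates at $\sigma=0$. Even so, it keeps nearly horizontal and nearly vertical tangents apart.

\begin{lemma}\label{l:corner}
There is an absolute constant $\nu\in(0,1/100)$ such that the following holds. If a smooth solution has $0<\sigma\le1+\nu/8$ on $[0,T]$, then
\[
|\sigma(t,s)-\sigma(t,s')|\le1-\nu\qquad\text{for }|s-s'|\le t\le T.
\]
\end{lemma}

\begin{proof}
All constants in this proof are absolute and independent of $\nu$. We show that $\sigma$ never has contact with
\[
\omega(\xi)=1-2\nu+\nu\sqrt{\xi/t}.
\]
Contact requires $\xi\le9t$, so there is none at small times. Suppose that there is a first contact. We use the notation of Section 4 with $u=\sigma$ and \eqref{e:Qtilde}, so that $x<y$ now denote values of $s$. We have
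\[
0<q_-\le3\nu,\qquad d\ge1-2\nu,\qquad \kappa\xi=\tfrac\nu2\sqrt{\xi/t}\le\tfrac32\nu.
\]
The time derivative of the barrier is $-\kappa\xi/t\ge-9\kappa$, and the last integral in Lemma \ref{l:twopoint} is at most $4\kappa$. Therefore
\begin{equation}\label{e:start}
D_++D_-\le C\kappa(1+I_++I_-).
\end{equation}

\emph{The steep point.} We have $G(p,q_-)\ge0$ for $q_-\le p\le1$, and $G(p,q_-)\ge-C\nu$ for $1\le p\le1+\nu/8$. For small $\nu$ this gives $\tilde Q(p,q_-)\ge\frac12(p-q_-)^2$ in both ranges, so
\begin{equation}\label{e:Dminus}
D_-\ge\frac12\int_\R\frac{e_-^2}{h^2}\,dh.
\end{equation}
Hence $I_-\le(2\xi D_-)^{1/2}$, and the term $C\kappa I_-$ in \eqref{e:start} is at most $\frac12D_-+C\kappa$.

\emph{The flat point.} Write $p=\bar v(y,h)$. Undoing the integration by parts,
\[
D_+=\int_\R\frac{2e_+(h)\,\Pi(p,q_+)\,v(y+h)}{W(p)^2}\frac{dh}{h^2}.
\]
Here $\Pi(p,q_+)\ge p/2$ if $q_+\le1$, and $\Pi(p,q_+)\ge p-\nu/8$ if $q_+>1$. So the integrand can be negative only if $q_+>1$ and $q_-\le p<\nu/8$. In that case $d>1-\nu$, which means $\xi>t$ and $\kappa\xi>\nu/2$. By \eqref{e:vrange} we always have
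\begin{equation}\label{e:floor}
v(y+h)\ge\kappa\xi/2\qquad\text{for }|h|\le\xi/4.
\end{equation}
The negative part is thus supported in $|h|>\xi/4$, and when it is present its integral is at most $C\nu/\xi\le C\kappa$. Let $P$ be the integral of the positive part, so that $D_+\ge P-C\kappa$.

Let $\ell$ be the largest number in $(0,\xi/8]$ such that $e_+\le1/4$ on $[-\ell,\ell]$. On this interval $p\ge1/2$ and $\Pi(p,q_+)\ge1/8$. Let $0<h\le\ell/4$. The integral of $v(y+\cdot)$ over $[h,4h]$ is at least $2h-hq_+\ge h/2$. Also $e_+\ge e_+(h)/4$ on $[h,4h]$, because $he_+(h)$ is nondecreasing. So $[h,4h]$ contributes at least $ce_+(h)/h$ to $P$. Integrating against $dh/h$, and doing the same for $h<0$, we get
\[
\int_{|h|<\ell/4}\frac{e_+}{h^2}\,dh\le CP,\qquad\text{hence}\qquad I_+\le C\xi P+C\log(\xi/\ell).
\]
Since $\kappa\xi\le3\nu/2$, for small $\nu$ the inequality \eqref{e:start} now becomes
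\begin{equation}\label{e:final}
P+D_-\le C\kappa\log(\xi/\ell).
\end{equation}

\emph{Conclusion.} If $\ell<\xi/8$, then $e_+=1/4$ at $\ell$ or at $-\ell$. On that side, for $\ell\le|h|\le2\ell$, we have $e_+\ge1/8$ and $p\ge1/4$. With \eqref{e:floor} this gives $P\ge c\kappa\xi/\ell$, and then \eqref{e:final} bounds $\xi/\ell$. So $\ell\ge c\xi$ in all cases. Consequently
\[
\int_{y-\ell}^y(v-q_-)=\ell\big(d-e_+(-\ell)\big)\ge c\xi.
\]
Thus $e_-\ge c$ on $[\xi,2\xi]$, and $D_-\ge c/\xi$ by \eqref{e:Dminus}. But \eqref{e:final} gives $D_-\le C\nu/\xi$, a contradiction for small $\nu$.
\end{proof}

\begin{proposition}\label{p:onesided}
There is an absolute constant $m_*>0$ such that, if $0<m\le m_*$ and $-m<f_0'<M$, then the smooth solution satisfies $-2m<f_x<M$ and $|f_{xx}|\le C(M)/t$.
\end{proposition}

\begin{proof}
Fix $\nu$ as in Lemma \ref{l:corner}. Define $\eta$ by $1+\eta=1/(1-2m)$, and take $m_*$ so small that $\eta\le3m\le\nu/8$. Suppose that $f_x$ first reaches $-2m$ at time $t$. Then $\sigma(t,\cdot)$ attains its maximum $\sigma_0=1+\eta$, say at $s=0$, and the right side of the first equation in \eqref{e:sigma} is nonnegative there. We show that the integral over $k>0$ is negative. By the symmetry $f\mapsto-f(t,-x)$ the same holds for $k<0$, which is a contradiction.

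Put $X(k)=k\bar\sigma(0,k)$ and $E(k)=\sigma_0k-X(k)$. Both are nondecreasing. Lemma \ref{l:chord}, applied to $-f$ with $q=m$, gives $k\ge(1-m)X(k)-Ct$. Hence $E(k)\ge mk-Ct$. Let $k_1$ be the first point with $E(k_1)=\nu t/4$, and let $\ell=k_1+t/2$. Then
\begin{equation}\label{e:ell}
\ell\le Ct/m.
\end{equation}

We claim that
\begin{equation}\label{e:claim}
\sigma\ge\nu/2\ \text{ on }[k_1,\ell],\qquad \bar\sigma(0,\cdot)\ge\nu/2\ \text{ on }(0,\ell].
\end{equation}
Lemma \ref{l:corner} gives $\sigma\ge\nu$ on $[0,t]$, which suffices if $k_1\le t/2$. Otherwise $\bar\sigma\ge\sigma_0-\nu/2$ on $[t/2,k_1]$, and $\sigma\ge\sigma_0-\nu/2$ at some point of $[k_1-t/2,k_1]$. Applying Lemma \ref{l:corner} at that point gives the first bound in \eqref{e:claim}, and the second follows.

Now $G(\bar\sigma,\sigma_0)=-2E\,\Pi(\bar\sigma,\sigma_0)/(kW(\bar\sigma)^2)$, where $\Pi(\bar\sigma,\sigma_0)=(1+2\eta)\bar\sigma-\eta$. By \eqref{e:claim}, $\Pi\ge\nu/4$ on $(0,\ell]$. Keeping only the interval $[k_1,\ell]$ and using \eqref{e:ell}, we obtain
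\[
\int_0^\ell G(\bar\sigma,\sigma_0)\,\sigma\,\frac{dk}{k^2}\le-\frac{ct^2}{\ell^3}\le-\frac{cm^2}\ell.
\]
For $k>\ell$ the integrand is positive only where $\bar\sigma<\eta$. There $G\le C\eta$ and $k>X/\eta$. Since $\sigma\,dk=dX$ and $X(\ell)\ge\nu\ell/2$,
\[
\int_\ell^\infty G(\bar\sigma,\sigma_0)\,\sigma\,\frac{dk}{k^2}\le C\eta^3\int_{X(\ell)}^\infty\frac{dX}{X^2}\le\frac{Cm^3}\ell.
\]
The constants are absolute, so the sum is negative for small $m_*$. This proves $f_x>-2m$.

As $2m<\sqrt3<\Phi(M)$, Proposition \ref{p:max}(i) gives $f_x<M$. Finally, let $q_-<0<q_+$ be values of $f_x(t,\cdot)$ at points at most $t/(1+M)$ apart. Lemma \ref{l:corner} gives $1/(1+q_+)\ge\nu$, so $q_+q_-\ge-2m/\nu\ge-1$. Proposition \ref{p:modulus} therefore applies with $r=1/(1+M)$.
\end{proof}

\section{Bounds near the Admissible Range}

\begin{proposition}\label{p:near}
Let $(M_0,m_0)\in\cA$, and let $\eta>0$ be small depending on $(M_0,m_0)$. If $-m_0-\eta<f_0'<M_0+\eta$, then the smooth solution satisfies $-m_0-3\eta<f_x<M_0+3\eta$ and $|f_{xx}|\le C(M_0,m_0)/t$.
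\end{proposition}

\begin{proof}
Constants depend only on $(M_0,m_0)$. Put $M=M_0+3\eta$ and $m=m_0+3\eta$, and suppose that $-m\le f_x\le M$ on $[0,T]$. Take $\eps$ from Proposition \ref{p:modulus} with $L=M_0+m_0+1$. For small $\eta$ we have $(1-\eps)[-m,M]\subset[-m_0,M_0]$, so
\begin{equation}\label{e:boot}
|f_{xx}|\le C/t\qquad\text{on }(0,T].
\end{equation}
By symmetry, it remains to show that $f_x$ cannot reach $M$ at time $T$.

Let $q\in[M_0,M]$. By Lemma \ref{l:Phi} and the smoothness of \eqref{e:N}, $N_{q,-m}\ge-C\eta$ on $[-m,q]$. Also, there is $\theta\in(0,(M_0+m_0)/4]$ such that $N_{q,-m}(p)\ge c(q-p)$ for $0\le q-p\le\theta$. Let $v$ and $p$ be as in Lemma \ref{l:identity} with $a=-m$. If $p\le q$ everywhere and $p\ge q-\theta$ on $(0,\ell)$, where $0<\ell\le\infty$, then \eqref{e:identity} gives
\begin{equation}\label{e:almost}
J[v]\le\frac{C\eta}\ell-c\int_0^\ell(q-p)(v+m)\frac{dh}{h^2}.
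\end{equation}

\emph{Step 1: a better bound for chords.} We claim that with $q=M_0+2\eta$,
\begin{equation}\label{e:better}
f(t,y)-f(t,x)\le q(y-x)+C_1\eta\log(1/\eta)\,t\qquad\text{for }x<y,\ t\le T.
\end{equation}
As in Lemma \ref{l:chord}, it suffices to bound \eqref{e:chord} by $C\eta\log(1/\eta)$ at a pair where $g(y)-g(x)$ has a positive maximum $B$. Put $\xi=y-x$. Since $f_x\le q+\eta$, we have $B\le\eta\xi$. Lemma \ref{l:chord} with slope $M_0+\eta$ gives $B\le Ct-\eta\xi$, so $\xi\le Ct/\eta$.

By \eqref{e:g}, the integrand in \eqref{e:chord} is nonpositive on $[x,y]$. The two outer ranges are symmetric, so consider $w>y$. For $0\le s\le\xi$ let $\zeta_s=z(y)-s(1,q)$. As $\zeta_\xi=z(x)+(0,B)$, replacing $z(x)$ by $\zeta_\xi$ changes the integral over $w>y$ by at most $CB/\xi\le C\eta$.

Next let $v_s(h)=q$ for $h\le s$ and $v_s(h)=f_x(y+h-s)$ for $h>s$. With $h=w-y+s$, the average $p_s(h)=\bar v_s(0,h)$ is the slope of the segment from $\zeta_s$ to $z(w)$. Direct differentiation gives
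\[
-\partial_sF(z(w)-\zeta_s)=\frac{Q(p_s(h),q)}{h^2}.
\]
We have $p_s\le q$ by \eqref{e:g}, and $p_s\ge q-\theta$ on $(0,s+ct)$ by \eqref{e:boot}. So \eqref{e:almost} yields
\[
\int_y^\infty\big[F(z(w)-\zeta_0)-F(z(w)-\zeta_\xi)\big]dw=\int_0^\xi J[v_s]\,ds\le\int_0^\xi\frac{C\eta}{s+ct}\,ds\le C\eta\log(1/\eta).
\]
This proves \eqref{e:better}.

\emph{Step 2: the slope.} Suppose that $f_x(T,x)=M$. Then $f_{xx}=0$ and $f_{xt}\ge0$ there. We reach a contradiction by showing that $J[v]<0$ for both functions $v(h)=f_x(T,x\pm h)$. We use \eqref{e:almost} with $q=M$. Let $\ell$ be the first point where $p=M-\theta$, or $\ell=\infty$ if there is none.

Suppose first that $\ell\ge\eta^{-1/4}T$. Put $h_1=2C_1\log(1/\eta)T$, so that $2h_1\le\ell$ for small $\eta$. By \eqref{e:better}, $M-p\ge\eta/2$ on $[h_1,2h_1]$. Moreover,
\[
\int_{h_1}^{2h_1}(v+m)\ge2h_1(M+m-\theta)-h_1(M+m)\ge ch_1.
\]
Hence $J[v]\le C\eta/\ell-c\eta/h_1$, which is negative for small $\eta$.

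Suppose instead that $\ell<\eta^{-1/4}T$. Let $h_2\le\ell$ be the first point where $v=M-\theta$. By \eqref{e:boot}, $\theta/2\le M-v\le\theta$ on an interval $[h_2-cT,h_2]\subset(0,\ell]$. On the right half of this interval, $h(M-p)=\int_0^h(M-v)\ge c'T$ and $v+m\ge c'$. Hence
\[
J[v]\le\frac{C\eta}\ell-\frac{cT^2}{\ell^3}\le\frac{C\eta-c\eta^{1/2}}\ell,
\]
which is again negative for small $\eta$.
\end{proof}

\section{Regularity in Time}

We now construct the solutions of Theorems \ref{t:main} and \ref{t:beyond}. Let $\phi_n$ be a standard sequence of mollifiers, and let $\chi\in C_c^\infty(\R;[0,1])$ equal $1$ near the origin. Put
\[
f_0^n(x)=(1-1/n)\,\chi(x/n^2)\,(f_0*\phi_n)(x).
\]
For large $n$ these data satisfy the assumed slope bounds strictly. By Sections 2 through 8, the corresponding solutions $f^n$ are global. They are uniformly bounded, and they satisfy the asserted slope bounds and \eqref{e:curv}.

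Write $p=\delta_hf(x)/h$ and $q=f_x(x)$. For any $r>0$, adding the odd function $q/h$ for $|h|>r$ turns \eqref{e:f} into
\begin{equation}\label{e:split}
f_t=\int_{|h|<r}\frac{p-q}{1+p^2}\frac{dh}h+\int_{|h|>r}\frac{p+qp^2}{1+p^2}\frac{dh}h.
\end{equation}
Take $r=1$. For $f^n$, the first integrand is bounded by $C\min\{1/t,1/|h|\}$ and the second by $C/h^2$, where $C$ now also depends on $\|f_0\|_{L^\infty}$. Thus $|f^n_t|\le C(1+\log_+(1/t))$, which is integrable at $t=0$. Interpolating with \eqref{e:curv}, we see that $f_x^n$ is bounded in $C^{1/2}([t_0,\infty)\times\R)$ for every $t_0>0$.

A subsequence of $f^n$ therefore converges locally uniformly on $[0,\infty)\times\R$ to a function $f\in C([0,\infty);L^\infty)$ with data $f_0$, and $f_x^n\to f_x$ locally uniformly for $t>0$. The slope and curvature bounds pass to the limit. So does \eqref{e:split}, by dominated convergence.

Finally, take two points of $[t_0,\infty)\times\R$ at distance $\varrho<1/2$. The corresponding integrands in \eqref{e:split} differ by at most $C\min\{1,\varrho^{1/2}/|h|\}$ for $|h|<1$, and by at most $C\varrho^{1/2}/h^2$ for $|h|>1$. So the values of $f_t$ differ by at most $C\varrho^{1/2}\log(1/\varrho)$. Hence $f$ is a classical solution in $C^{1,\alpha}_{loc}((0,\infty)\times\R)$ for all $\alpha<1/2$. Only uniqueness remains.

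\appendix

\section{Uniqueness}

Uniqueness under a continuity assumption on the slope is proved for decaying solutions in \cite{CGSV}, and a weak-strong version appears in \cite{CNX}. We give a proof in the same spirit which needs no decay. Let $f_0'$ be uniformly continuous, and let $f$ be the solution constructed above, with $|f_x|\le L$.

\begin{lemma}\label{l:uc}
For every small $\eta>0$ there is $r>0$ such that $|f_x(t,y)-f_x(t,x)|\le3\eta$ for all $t>0$ and $|y-x|\le r$.
\end{lemma}

\begin{proof}
By \eqref{e:curv}, it suffices to prove this for $u=f^n_x$ on a short time interval, uniformly in $n$. The functions $(f_0^n)'$ are uniformly equicontinuous. After a rescaling independent of $n$, they have modulus $\eta/2+\xi$. We show that, for large $K$, there is no contact with
\[
\omega(\xi)=\eta+Kt+\min\{\xi,2L\}
\]
while $t\le\eta/K$.

At a first contact we have $\xi<2L$, $\kappa=1$ and $u_t(y)-u_t(x)\ge K$. By \eqref{e:ebound}, $e_\pm(h)\le4\eta\le1$ for $|h|\le\eta$. Also $A(p,q)\ge c$ when $p,q\in[-L,L]$ and $|p-q|\le1$. With $S=\int_{|h|<\eta}(e_++e_-)h^{-2}dh$, it follows that
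\[
D_++D_-\ge cS-C_\eta,\qquad I_++I_-\le\eta S+C_\eta.
\]
For small $\eta$, Lemma \ref{l:twopoint} then gives
\[
K\le-\tfrac c2S+C_\eta+C|\log\xi|.
\]
If $\xi\le\eta/2$, then $S\ge c\eta/\xi$ by \eqref{e:overlap}. So the right side is bounded above in terms of $\eta$ and $L$ alone, a contradiction for large $K$.
\end{proof}

Let $g$ be another classical solution with data $f_0$. Fix $0<t_0<T$, and increase $L$ so that $|g_x|\le L$ on $[0,T]$. Take $r$ from Lemma \ref{l:uc}, with $10\eta L<1$. We will use the identity
\begin{equation}\label{e:mono}
\frac{\tilde p-q}{1+\tilde p^2}-\frac{p-q}{1+p^2}=(\tilde p-p)\,\frac{1+q^2+(p-q)(q-\tilde p)}{(1+p^2)(1+\tilde p^2)}.
\end{equation}

For $0<\eps<\eta$ let $f^\eps=f+\eps\sqrt{1+x^2}$. Given $t\in[t_0,T]$, let $x$ be a maximum point of $g-f^\eps$. There $g_x=f^\eps_x=:q$ and $\delta_hg\le\delta_hf^\eps$. For $|h|<r$ put $p=\delta_hf^\eps/h$ and $\tilde p=\delta_hg/h$. Then $|p-q|\le5\eta$ and $|q-\tilde p|\le2L$, so the last fraction in \eqref{e:mono} is positive.

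Consequently the first integral in \eqref{e:split} is no larger for $g$ than for $f^\eps$. By \eqref{e:curv}, its values for $f^\eps$ and $f$ differ by $O(\eps)$. The values of the second integral for $g$ and $f$ differ by at most $C\|g-f\|_{L^\infty}+O(\eps)$. Thus at $x$,
\[
(g-f)_t\le C\|(g-f)(t,\cdot)\|_{L^\infty}+O(\eps),
\]
where $C$ depends only on $L$ and $r$, and the error is uniform on $[t_0,T]$.

The function $t\mapsto\max_x(g-f^\eps)$ is Lipschitz on $[t_0,T]$. Wherever it is differentiable, its derivative equals $(g-f)_t$ at a maximum point. We integrate in time and let $\eps\to0$, and then repeat the argument for $-g$ and $-f$. Gr\"onwall's inequality gives
\[
\|(g-f)(T,\cdot)\|_{L^\infty}\le e^{CT}\|(g-f)(t_0,\cdot)\|_{L^\infty}.
\]
Letting $t_0\to0$ shows that $g=f$. This completes the proofs of Theorems \ref{t:main} and \ref{t:beyond}.

\end{document}
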